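\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\lev}{\operatorname{lev}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{claim}{Claim}
\newtheorem*{add}{Addendum}
\title{\Large\bf On the topology of the space of negatively curved metrics with finite volume and arbitrary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that, in every dimension at least four, a nonempty space of complete, finite volume, pinched negatively curved metrics has infinitely many path components, and that all but finitely many of its homotopy groups are infinitely generated. No condition is imposed at infinity, and the classes survive in the space of all complete nonpositively curved metrics.
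\end{abstract}

\section{Introduction}

Let $M$ be a connected smooth $n$-manifold without boundary, compact or not. We write $MET^{\le0}(M)$ for the space of complete metrics on $M$ with nonpositive sectional curvature, in the compact-open $C^\infty$-topology. The subspace $MET^{<0}(M)$ consists of the metrics of finite volume whose curvature lies between two negative constants, which may depend on the metric. For $g\in MET^{<0}(M)$, let $MET^{<0}_\infty(M,g)$ be the direct limit, over compact sets $K\subset M$, of the subspaces of metrics equal to $g$ outside $K$. There are continuous inclusions
\[
MET^{<0}_\infty(M,g)\to MET^{<0}(M)\to MET^{\le0}(M).
\]
For an abelian group $A$, let $A^\infty$ be the sum of countably many copies of $A$. Our result is the following.

\begin{thm}\label{main}
Suppose that $n\ge4$ and that $MET^{<0}(M)$ is nonempty. Let $\mathcal M$ be any of the three spaces above, and let $\mathcal K$ be any path component of $\mathcal M$.
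\begin{enumerate}
\item $\mathcal M$ has infinitely many path components.
\item $\pi_k(\mathcal K)$ contains $\Z^\infty$ if $k\ge1$ equals $w(n-2)-n$ or $w(n-2)-n+1$ for an integer $w\ge2$. For $n=4$ this is every $k\ge1$.
\item $\pi_1(\mathcal K)$ contains $(\Z/2)^\infty$ if $n\ge5$. If $n\ge7$, then $\pi_{2l(p-1)-2}(\mathcal K)$ contains $(\Z/p)^\infty$ for every odd prime $p$ and every $l\ge1$.
\item $\pi_k(\mathcal K)$ is infinitely generated for all but finitely many $k$, and for every $k\ge1$ if $n\le7$.
\item $H^k(\mathcal K;\Z/2)$ is infinite dimensional for every $k\ge1$.
\end{enumerate}
\end{thm}

Bustamante \cite{Bu} treated the smallest space, $MET^{<0}_\infty(M,g)$. He proved item 1 for $n\ge10$, the first part of item 3 for $n\ge14$, and the case $l=1$ of the second part for $n>4p+2$. His work extends that of Farrell and Ontaneda on closed manifolds, in negative curvature \cite{FO1} and in nonpositive curvature \cite{FO2}. (The latter paper asks only that $\pi_1M$ be word hyperbolic, and lowers $14$ to $12$.) These results rest on stable pseudoisotopy theory. They need $n\ge10$, and give torsion classes in degrees bounded in terms of $n$. Thus Theorem \ref{main} goes beyond them for closed negatively curved manifolds as well.

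One would like item 4 for all $k\ge1$ and all $n\ge4$. For each $n\ge8$ we leave finitely many degrees undecided, the first being $k=3$. We prove nothing in dimension three.

As in \cite{FO1,Bu}, we move a metric by diffeomorphisms supported near a closed geodesic, and study the result in the compactified cyclic cover, a device that goes back to Farrell and Jones \cite{FJ}. The diffeomorphisms are built from the barbells of Budney and Gabai \cite{BG}. They used counts of collinear points to show that $\pi_{n-4}$ of the automorphism groups of solid tori and of hyperbolic manifolds is infinitely generated, and our counts are modelled on theirs. See \cite{Ni} for closed $4$-manifolds of variable curvature, and \cite{Wa,LM} for other calculations on solid tori. Those results concern automorphism groups rather than spaces of metrics.

The main new point is that the broken geodesics through the orbits of a deck transformation define stable cohomotopy classes on all of $MET^{\le0}(M)$. Section \ref{geo} contains the estimate that replaces control at infinity. The classes are defined in Section \ref{hopf} and evaluated on families of diffeomorphisms in Section \ref{diff}. Theorem \ref{main} is proved in Section \ref{final}.

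\section{Geodesics of nonpositively curved metrics near infinity}\label{geo}

Fix $g_0\in MET^{<0}(M)$, scaled to have curvature at most $-1$. Let $X$ be the universal cover of $M$ and $\Gamma$ the deck group, which is torsion free. The distance $d$, the segments $[x,y]$ and the visual compactification $\overline X=X\cup\partial X$ always refer to $g_0$. For $g\in MET^{\le0}(M)$ we write $d_g$ and $[x,y]_g$. The segment $[x,y]_g$ is minimizing and depends continuously on $(g,x,y)$.

There is a $\Gamma$-invariant, locally finite collection of open horoballs with disjoint closures such that $\Gamma$ acts cocompactly on the complement $X_0$ of their union \cite{Eb,BGS}. It is empty if $M$ is closed. From now on \emph{horoball} means a member of this collection.

Let $\mathcal C\subset MET^{\le0}(M)$ be compact. Cocompactness and completeness give an increasing function $\omega\ge1$ such that
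\begin{equation}\label{omega}
d_g(x,y)\le\omega(d(x,y)),\qquad d(x,y)\le\omega(d_g(x,y))
\end{equation}
for all $g\in\mathcal C$, $x\in X_0$ and $y\in X$. Let $Y(x,y)$ be the union of $[x,y]$ and the closed horoballs that meet it. The next lemma is a relative Morse lemma (compare \cite{DS}).

\begin{lemma}\label{morse}
There is $R$ such that $[x,y]_g$ lies in the $R$-neighborhood of $Y(x,y)$ for all $g\in\mathcal C$ and all $x,y\in X$.
\end{lemma}

\begin{proof}
Put $Y=Y(x,y)$. For $u\notin Y$ choose a nearest point $Pu\in Y$. It is a frontier point of $Y$, so it lies in $X_0$. Any two points of $Y$ are joined in $Y$ by three geodesic segments. By thinness of triangles there is therefore a universal constant $C_0$ such that $Y$ is $C_0$-quasiconvex, and such that $[u,v]$ passes within $C_0$ of both $Pu$ and $Pv$ whenever $d(Pu,Pv)>C_0$.

It follows that, for a universal $C\ge C_0$, we have $d(Pu,Pv)\le C$ in each of two cases:
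\begin{itemize}
\item[a)] $d(u,v)<d(u,Y)-C$;
\item[b)] $u$ and $v$ lie in a closed horoball $\overline H$ not contained in $Y$.
\end{itemize}
In case a), $[u,v]$ does not come within $C_0$ of $Y$. In case b), a large value of $d(Pu,Pv)$ would give a long segment in $\overline H$ within $2C_0$ of $Y$. Its midpoint would lie deep inside $H$, although $Y$ misses $H$.

Set $\rho=4\omega(C)$ and $R_0=\omega(\rho)+C+1$. Consider a subsegment of $[x,y]_g$, of $g$-length $L$, that stays at distance at least $R_0$ from $Y$ and whose endpoints $u,v$ are at distance exactly $R_0$. Walk along it from $u$ to $v$ as follows. From a point of $X_0$, advance by $g$-length $\rho$. From a point in a horoball, advance until leaving that horoball. There are at most $2L/\rho+3$ steps, and each falls under a) or b). Join $u$ to $v$ through the projections of the successive points. Then \eqref{omega} gives
\[
L\le2\omega(R_0)+(2L/\rho+3)\,\omega(C),
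\]
so $L\le4\omega(R_0)+6\omega(C)$. By \eqref{omega} again, the subsegment lies within $\omega(\omega(R_0)+L)$ of $Pu$.
\end{proof}

\begin{propo}\label{vis}
Let $g_i\in\mathcal C$ and $z_i\in[x_i,y_i]_{g_i}$. Suppose that $x_i,y_i,z_i$ converge in $\overline X$ to points $\xi,\eta,\zeta\in\partial X$. Then $\zeta\in\{\xi,\eta\}$.
\end{propo}

\begin{proof}
We pass to subsequences freely. We first show that if $\xi\ne\eta$, then the segments $[x_i,y_i]_{g_i}$ meet a fixed compact set.

The line from $\xi$ to $\eta$ lies in no closed horoball. So there is a convergent sequence $o_i\in[x_i,y_i]$ outside the closed horoballs. By Lemma \ref{morse} and connectedness, some $q_i\in[x_i,y_i]_{g_i}$ is within $R$ of both $Y(x_i,o_i)$ and $Y(o_i,y_i)$. Suppose that $q_i\to\theta\in\partial X$. The visual diameters of distinct horoballs tend to zero. Hence either $\theta$ is the center of a horoball whose closure meets $[x_i,o_i]$ for large $i$, or $\theta=\xi$ and $\theta$ is not the center of a horoball. The same alternative holds for $[o_i,y_i]$ and $\eta$. As $\xi\ne\eta$, one closed horoball meets both $[x_i,o_i]$ and $[o_i,y_i]$. By convexity it contains $o_i$, a contradiction. Thus $q_i$ is bounded.

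Now suppose that $\zeta\notin\{\xi,\eta\}$. By the first part there are bounded sequences $p_i\in[x_i,z_i]_{g_i}$ and $q_i\in[z_i,y_i]_{g_i}$. Then $d_{g_i}(p_i,z_i)\le d_{g_i}(p_i,q_i)$ is bounded. By \eqref{omega} so is the sequence $z_i$, which is absurd.
\end{proof}

\begin{lemma}\label{avoid}
If $g\in MET^{\le0}(M)$, $1\ne\gamma\in\Gamma$ and $m\ge1$, then $\gamma^mx\notin[x,\gamma^{-1}x]_g$ for all $x\in X$.
\end{lemma}

\begin{proof}
Otherwise $\gamma^{j+m}x\in[\gamma^jx,\gamma^{j-1}x]_g$ for all $j$. A $d_g$-ball containing $\gamma^{-1}x,\dots,\gamma^{m-1}x$ is convex, so by induction it contains every $\gamma^jx$ with $j\ge0$. This contradicts proper discontinuity.
\end{proof}

An element of $\Gamma$ is \emph{primitive} if it is not a proper power.

\begin{lemma}\label{prim}
There is an infinite set $\mathcal P\subset\Gamma$ of primitive, orientation preserving, hyperbolic elements, none of which is conjugate to another or to the inverse of another.
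\end{lemma}

\begin{proof}
The group $\Gamma$ is nonelementary, so it contains orientation preserving hyperbolic elements $a,b$ with no common fixed point. By discreteness, $b$ does not interchange or otherwise match the fixed points $a^\pm$ of $a$; in particular $b^{-1}a^-\ne a^+$. Let $o$ lie on the axis of $a$, let $\ell$ be the translation length of $a$, and put $c_N=a^Nb$. Then $c_No\to a^+$ and $c_N^{-1}o\to b^{-1}a^-$. So for large $N$ the element $c_N$ is hyperbolic, with translation length $N\ell+O(1)$, and its axis passes within $O(1)$ of $a^io$ for $0\le i\le N$.

Suppose that $c_N=c^k$ with $k\ge2$. Then $c$ translates this axis by at most $N\ell/2+O(1)$. For each $0\le i\le N/3$ there is thus a $j$ such that $a^{-j}ca^i$ belongs to a finite set independent of $N$. For large $N$ two of these elements coincide, so $c$ conjugates a nontrivial power of $a$ to a power of $a$. Then $c$, and hence $b$, preserves the axis of $a$, which is false. So $c_N$ is primitive for large $N$. The translation lengths tend to infinity, and the lemma follows.
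\end{proof}

Let $\tau$ be translation by the first basis vector $e_1$. For $\gamma\in\mathcal P$, the closed $g_0$-geodesic of $\gamma$ has trivial normal bundle. The normal exponential map therefore gives a homeomorphism
\begin{equation}\label{chart}
\R\times D^{n-1}\cong\overline X-\{\gamma^+,\gamma^-\}
\end{equation}
that is a diffeomorphism on the interior and carries $\tau$ to $\gamma$ \cite[Section 2]{FO1}. We fix one such chart for each $\gamma$.

\section{Hopf invariants of families of metrics}\label{hopf}

Write points of $\R^n$ as $x=(\lev x,x')\in\R\times\R^{n-1}$, and call $\lev x$ the \emph{level} of $x$. The direction $e_n$ is \emph{vertical}, and $\pi:\R^n\to\R^{n-1}$ forgets the last coordinate. Families are parametrized by finite complexes $T$, and we often omit the parameter $s\in T$. Fix a sequence $\bb=(b_1,\dots,b_w)$ of distinct positive integers, and put
\[
d=d_w=w(n-2)-n+1.
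\]
Let $F=\R^n-\{b_1e_1,\dots,b_we_1\}$. The rays $L_i=\{b_ie_1-te_n: t>0\}$ are disjoint and closed in $F$. They lie in $Q=\{u:u_1\ge1/2,\ u_n\le0\}$.

Call a continuous map $f:T\times(\R^n/\tau)\times(0,\infty)\to F$ \emph{admissible} if $f^{-1}(Q)$ is compact. In that case
\[
Z(f)=\{(s,x,r_1<\dots<r_w): f(s,x,r_i)\in L_i\text{ for all }i\}
\]
is a compact subset of a copy of $T\times S^1\times\R^{n-1+w}$. On the open set where every $f(s,x,r_i)$ has negative last coordinate, $Z(f)$ is cut out by the $w(n-1)$ equations $\pi f(s,x,r_i)=b_ie_1$. The Pontryagin--Thom construction gives a class in unreduced stable cohomotopy,
\[
\WW(f)=(W(f),W'(f))\in\pi^d_{st}(T\times S^1)=\pi_{st}^d(T)\oplus\pi_{st}^{d-1}(T).
\]
Here $W$ is the restriction to $\lev x=0$. We add the subscript $\bb$ when needed. These are Hopf invariants in the geometric form of Boardman and Steer \cite{BS}.

We use only the basic properties of the construction. The class is natural in $T$ and additive over disjoint parts of the zero set. It is unchanged by any deformation of the equations whose total zero set is compact. If $T$ is a closed oriented manifold of dimension $d$, the signed number of zeros with $\lev x=0$ is denoted by $\deg W$. If $T$ has dimension $d-1$, the signed number of all zeros is denoted by $\deg W'$. For $T=S^k$, the reduced parts of $W$ and $W'$ lie in the stable stems $\pi^{st}_{k-d}$ and $\pi^{st}_{k-d+1}$.

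\begin{defin}\label{tails}
Let $U$ be $\R^n$ or the open cylinder $\{|x'|<1\}$. A \emph{system of tails} on $U$ is a continuous $\tau$-equivariant map $c:U\times[0,\infty)\to U$ with the following properties.
\begin{itemize}
\item[i)] $c(x,0)=x$, and $\lev c(x,r)\to-\infty$ as $r\to\infty$, uniformly for $x$ in compact sets.
\item[ii)] If $U$ is the cylinder, then $\inf|c(x,r)-\tau^{b_i}x|>0$ for each $i$.
\item[iii)] If $U=\R^n$, then $c(x,r)\ne\tau^{b_i}x$ for each $i$. Moreover, for some $\rho$, we have $c(x,r)=x-re_1$ when $|x'|\ge\rho$, and $|c(x,r)'|\le\rho$ when $|x'|\le\rho$.
\end{itemize}
In a family, these conditions must hold uniformly in the parameter.
\end{defin}

For a family on $\R^n$ the map $f=c(x,r)-x$ is admissible, and we set $\WW(c)=\WW(f)$.

A family $c$ on the cylinder is first extended to $\R^n$. Choose $\epsilon<1/2$ smaller than the infima in ii). Let $\bar x$ be the point of $\{|y'|\le1-\epsilon\}$ nearest to $x$. Let $c_0(x,\cdot)$ run along the segment from $x$ to $\bar x$ in unit time and then follow $c(\bar x,\cdot)$. Put
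\[
\hat c(x,r)=(1-\mu)\,c_0(x,r)+\mu\,(x-re_1),
\]
where $\mu$ is $0$ for $|x'|\le2$, is $|x'|-2$ for $2\le|x'|\le3$, and is $1$ for $|x'|\ge3$.

This tail misses $\tau^{b_i}x$. For $|x'|<1$ that follows from $|x-\bar x|<\epsilon$. For $1\le|x'|<3$ it follows from
\begin{equation}\label{inside}
|\hat c(x,r)'|<|x'|\qquad(r>0).
\end{equation}
So $\hat c$ is a family of systems on $\R^n$, and we set $\WW(c)=\WW(\hat c)$. Varying $\epsilon$ gives a homotopy. Hence $\WW(c)$ is well defined, natural and homotopy invariant.

\begin{propo}\label{metric}
Let $\gamma\in\mathcal P$, and identify $X$ with the open cylinder by \eqref{chart}. For $g\in MET^{\le0}(M)$, let $c^g(x,\cdot)$ be the broken $g$-geodesic through $x,\gamma^{-1}x,\gamma^{-2}x,\dots$, taking unit time on each segment. Then any family $g_s$ gives a family $c^{g_s}$ of systems of tails.
\end{propo}

\begin{proof}
Continuity, equivariance and i) are clear. Suppose that ii) fails for $b=b_j$. By equivariance we may assume that $s_i\to s$, that $x_i\to x$ in the closed cylinder, and that points
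\[
z_i\in[\gamma^{-m_i}x_i,\gamma^{-m_i-1}x_i]_{g_{s_i}},\qquad m_i\ge0,
\]
converge to $\gamma^bx$. If $x\in X$, then $m_i$ is bounded by i), and the limit contradicts Lemma \ref{avoid}. If $x\in\partial X$, the endpoints subconverge to points of $\{\gamma^{-m}x:m\ge0\}\cup\{\gamma^-\}$. This set does not contain $\gamma^bx$, which contradicts Proposition \ref{vis}.
\end{proof}

We denote the resulting invariant of a family of metrics by $\WW^\gamma(g_s)$.

Let $G$ be the group of diffeomorphisms of $\R^n$ that commute with $\tau$ and have support in some cylinder $\{|x'|\le\rho\}$, with the direct limit topology. After conjugation by dilations of $x'$, any family in $G$ is supported in as thin a cylinder as we like. The group $G$ acts on systems of tails by
\[
(h\cdot c)(x,r)=h(c(h^{-1}x,r)).
\]
For a family $h$ in $G$ put $\WW(h)=\WW(h\cdot\ell)$, where $\ell(x,r)=x-re_1$.

\begin{lemma}\label{add}
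Let $h$ be a family in $G$.
\begin{enumerate}
\item[1)] $\WW(h\cdot c)=\WW(h)+\WW(c)$ for every family $c$ of systems on $\R^n$. The same holds on the cylinder if $h$ is supported in $\{|x'|\le1/2\}$. In particular $\WW(hh')=\WW(h)+\WW(h')$.
\item[2)] $\WW(h)$ is the class of the admissible map $h(x+re_n)-h(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $\rho$ be as in iii). Conjugating by translations, move the support of $h$ into $\R\times B$, where $B$ is a ball disjoint from $\{|x'|\le\rho\}$. Then $h\cdot c$ equals $h\cdot\ell$ for $x'\in B$ and equals $c$ elsewhere. So its zero set is the disjoint union of the other two.

On the cylinder, $\widehat{h\cdot c}$ and $h\cdot\hat c$ agree except where $2<|x'|<3$. There both satisfy \eqref{inside}, so the linear homotopy between them is a family of systems.

2) Substitute $(1-t)x+th(x)$ for $x$ in $h(h^{-1}x-re_1)-x$. This is an admissible homotopy to $h(x-re_1)-h(x)$. Next consider $h(x+rv)-h(x)$, where $v$ turns from $-e_1$ to $e_n$ through a right angle. This map takes values in $F$, because $h$ is injective and commutes with $\tau$. It stays within bounded distance of $rv$, which is at distance at least $r$ from $Q$. So on the preimage of $Q$ the variable $r$ is bounded above, and by uniform continuity it is bounded away from zero. On that preimage $x$ or $x+rv$ lies in the support of $h$. Hence the homotopy is admissible.
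\end{proof}

By 2), we can compute $\WW(h)$ from the following configurations, which we call \emph{solutions}. A solution consists of a parameter $s$ and points $x_0,\dots,x_w$ in increasing order on a vertical line, taken modulo $\tau$, such that
\begin{equation}\label{sol}
h_s(x_i)\text{ lies vertically below }\tau^{b_i}h_s(x_0)\qquad(1\le i\le w).
\end{equation}

\section{Diffeomorphisms of the solid torus}\label{diff}

The purpose of this section is to prove the following.

\begin{thm}\label{diffeos}
Let $n\ge4$.
\begin{enumerate}
\item[1)] Let $2\le i\le(n-1)/2$ and $k\ge0$. For each $\alpha\in\pi_{i+k+1}(S^i)$ there is a class in $\pi_kG$ on which $W_{(1)}$ is, up to sign, the stable class of $\alpha$. For $k\ge1$ it depends additively on $\alpha$.
\item[2)] For each $w\ge2$ there are a sequence $\bb$ of length $w$, a class in $\pi_{d_w-1}G$ with $W'_\bb=\pm1$, and a class in $\pi_{d_w}G$ with $W_\bb=\pm1$.
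\end{enumerate}
\end{thm}

Let $I=[0,1]$ and $1\le i\le j\le n-2$. Let $\Sigma$ be obtained by joining
\[
N_1=S^i\times D^{n-1-i}\quad\text{and}\quad N_2=S^j\times D^{n-1-j}
\]
by a band $D^{n-2}\times I$. The manifold $V=\Sigma\times I$ is a \emph{barbell}. Let $C_1\subset N_1\times I$ and $C_2\subset N_2\times I$ be fibers over points of $S^i$ and $S^j$, chosen away from the band. The next lemma is due to Budney and Gabai \cite[Section 2]{BG}. We recall the argument.

\begin{lemma}\label{barbell}
For $\alpha\in\pi_{k+n-j}(S^i)$ there is a family $\beta_s$, $s\in D^k$, of diffeomorphisms of $V$ with support in the interior, equal to the identity for $s$ near $\partial D^k$, such that the framed manifold
\[
K=\{(s,z)\in D^k\times C_2:\beta_s(z)\in C_1\}
\]
represents $\pm\alpha$. For $k\ge1$ the class of $\beta$ is additive in $\alpha$.
\end{lemma}

\begin{proof}
The manifold $E=S^i\times D^{j+1-i}$ is parallelizable. Let $E^\circ$ be the complement in $E$ of a small open ball. Up to corners, $V=E^\circ\times D^{n-j-1}$ and $C_2=J\times D^{n-j-1}$, where $J$ is an arc from the ball to $\partial E$.

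Regard $\alpha$ as a family, over $D^k\times D^{n-j-1}$, of loops of embeddings of the ball in $E$. Isotopy extension turns it into a family of diffeomorphisms of $E^\circ$. Applying these fiberwise over $D^{n-j-1}$ defines $\beta$. The ambient isotopy shows that the image of $J$ is homotopic in $E$, rel endpoints and in families, to the given loop followed by $J$. So after projection to $S^i$ the family $\beta_s|_{C_2}$ represents $\pm\alpha$. This projection is homotopic to the collapse map of $C_1$, which gives the statement about $K$. Additivity holds because isotopy extension is a connecting homomorphism.
\end{proof}

Given an embedding $\Sigma\subset\R^{n-1}$ and a function $\chi$ on $\Sigma$, define
\[
e:V\to\R^n,\qquad e(p,t)=(p,\chi(p)+t).
\]
If the $\tau$-translates of $e(V)$ are disjoint, then $e\beta_se^{-1}$ and its translates define a family $h_s$ in $G$. We call it the \emph{implanted family}.

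\begin{proof}[Proof of Theorem \ref{diffeos}, 1)]
Take $j=n-1-i$. Place $S^i$ in $\{-1<\lev<0\}\subset\R^{n-1}$ and $S^j$ in $\{0<\lev<1\}$, with $\tau S^i$ meeting $S^j$ transversally in two points. Join them, within $\{|\lev|<1\}$, by a band that crosses level $0$ once, in a flat disc $D_0$. By general position, $\Sigma$ overlaps its translates only in the two boxes of $\tau N_1\cap N_2$ and their translates. Let $\chi=0$ on $N_1$. Let $\chi=-2$ on one of the two boxes, $A_2=\tau A_1$, and $\chi=2$ on the other.

Give $A_1$ and $A_2$ matching coordinates $(u,v)\in D^i\times D^j$, with $u$ along $S^i$ and $v$ along $S^j$. We may take $C_1=\{u=0\}\subset A_1\times I$ and $C_2=\{v=0\}\subset A_2\times I$.

Consider a solution of level $0$ for the implanted family, with $\bb=(1)$. The levels of $h(x_0)$ and $h(x_1)$ lie in $(-1,1)$ and differ by $1$. So both points are moved by $h$, and they come from $D_0\times I$. In the coordinates of $V$, the solutions are therefore the pairs $x_0=(p,t_0)$, $x_1=(p,t_1)$ with $p\in D_0$, $t_0<t_1$ and
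\[
\beta x_0=(u_0,v_0,\cdot)\in A_1\times I,\qquad \beta x_1=(u_1,v_1,\cdot)\in A_2\times I,\qquad u_0=u_1,\quad v_1=v_0.
\]

Deform the equations to $u_0=\lambda u_1$, $v_1=\lambda v_0$, with $\lambda$ going from $1$ to $0$. Both points and their images stay in the support of $\beta$. This keeps $|v_0|$ and $|u_1|$, and hence all four coordinates, away from $1$. Also $t_0\ne t_1$, since the images lie in different boxes. So the total zero set is compact. At $\lambda=0$ the conditions read
\[
\beta_s(p,t_0)\in C_1,\qquad\beta_s(p,t_1)\in C_2.
\]

Now impose these conditions for $0\le t_0\le t_1\le1$ and for $p$ in the whole part of $\Sigma$ on the $N_2$ side of $D_0$. After a perturbation they define a compact framed manifold. On it $t_0\ne t_1$, and $(p,t_0)$ lies in the support of $\beta$. So its boundary lies in the faces $p\in D_0$ and $t_1=1$. The first face gives $W_{(1)}(h)$. On the second, $\beta_s(p,1)=(p,1)$, so the conditions say that $z=(p,t_0)\in C_2$ and $\beta_s(z)\in C_1$. This is the manifold $K$ of Lemma \ref{barbell}. On each face the Euclidean framing of the domain restricts to the standard one up to sign. Hence $W_{(1)}(h)=\pm[K]$.
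\end{proof}

For 2) we need a way to locate solutions. Suppose that $h$ is supported in a closed $\tau$-invariant set $S$ that meets each vertical line in at most two disjoint segments, called \emph{pieces}. Suppose that each piece has a real \emph{index}, which $\tau$ increases by $1$, and that $h$ changes the index of a point of $S$ by at most $\Lambda$. The \emph{gap} of a line with two pieces is the index of the upper piece minus that of the lower. We assume that gaps are nonzero.

Assign a point outside $S$, on a line that meets $S$, to the highest piece below it, or to the lowest piece if there is none below it. The line of a solution must meet $S$. For a solution, put
\[
\mu_i=\operatorname{index}(x_i)-\operatorname{index}(x_0),\qquad
\nu_i=\operatorname{index}(\tau^{b_i}hx_0)-\operatorname{index}(hx_i).
\]

\begin{lemma}\label{gaps}
Each $\mu_i$ is $0$ or the gap of the line through $x_0$, and $\mu_i\ne0$ implies $\mu_{i+1}=\mu_i$. Each $\nu_i$ is $0$ or the gap of the line through $hx_0$. We have
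\[
|b_i-\mu_i-\nu_i|\le2\Lambda.
\]
If $\mu_i=\nu_i=0$, then $x_0$ and $x_i$ lie in the same piece.
\end{lemma}

\begin{proof}
Only the last assertion is not immediate. Let $J$ be the piece to which $x_0$ and $x_i$ are assigned. If $x_0\notin S$, then $hx_0=x_0$. So $\tau^{-b_i}hx_i$, $x_0$, $x_i$ lie in this order on one line, and all three are assigned to $J$. The middle point is outside $J$, hence so is one of the others. Therefore $hx_i=x_i$, which contradicts $b_i\ne0$. If $x_i\notin S$, argue in the same way with $x_0$, $x_i$, $\tau^{b_i}hx_0$.
\end{proof}

In the next two proofs we reduce to a triangular system. This means that the equations come in groups, each involving one new group of unknowns. After a perturbation the Jacobian is block triangular. So if each group has a constant signed count, given a solution of the earlier groups, the total count is the product of these counts.

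\begin{propo}\label{two}
There is a based family $h:S^{n-4}\to G$ with $\deg W'_{(4,3)}(h)=\pm1$.
\end{propo}

\begin{proof}
Apply Lemma \ref{barbell} with $i=j=n-2$, $k=n-4$ and $\alpha$ the identity class. Embed $N_1$ and $N_2$ in $\R^{n-1}$ as thin shells around small spheres, disjoint modulo $\tau$. Going from $N_1$ to $N_2$, let the band pass into and out of the sphere of $\tau N_1$, and afterwards into and out of the sphere of $\tau^{-3}N_2$. As $n-1\ge3$, we may assume that these four boxes and their translates are the only overlaps between translates of $\Sigma$.

Let $\chi=0$ on the shells. Of the first two boxes of the band, let $\chi=-2$ on one, $B_1=\tau A_1$, and $\chi=2$ on the other. Of the last two, let $\chi=2$ on one, $B_2=\tau^{-3}A_2$, and $\chi=-2$ on the other. Here $A_1\subset N_1$ and $A_2\subset N_2$.

Flatten the shells near these boxes. Use matching coordinates $(u,v)\in D^{n-2}\times D^1$ on them, with $u$ along the sphere and $v$ along the band. Then $|v|=1$ lies in $\partial\Sigma$ on $A_1$ and $A_2$, and $|u|=1$ lies in $\partial\Sigma$ on $B_1$ and $B_2$. For $m=1,2$ put
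\[
C_m=\{u=0\}\subset A_m\times I,\qquad D_m=\{v=0\}\subset B_m\times I.
\]
The disc $D_1$ separates $A_1\times I$ from $D_2$. The disc $D_2$ separates $A_1\times I$ from $C_2$.

\emph{Locating the solutions.} Let $h$ be the implanted family. Give the pieces of $\tau^ae(V)$ the index $a$, so that $\Lambda=0$. The gaps are $\pm1$ and $\pm3$. Gap $1$ occurs only over the translates of $B_1$, and gap $3$ only over those of $B_2$.

By Lemma \ref{gaps}, $b_1=4$ forces $\{\mu_1,\nu_1\}=\{1,3\}$. Then $\mu_2=\mu_1$ and $\nu_2\in\{0,\nu_1\}$. So $b_2=3$ forces $\mu_1=\mu_2=3$, $\nu_1=1$ and $\nu_2=0$. The lines through $x_0$ and $hx_0$ have different gaps, so none of the three points is fixed by $h$. In the coordinates of $V$ the solutions are thus the triples
\[
x_0=(u,v,t_0)\in A_2\times I,\qquad x_m=(u,v,t_m)\in B_2\times I\quad(m=1,2),\qquad t_1<t_2,
\]
such that
\[
\beta x_0=(u_0,v_0,\cdot)\in A_1\times I,\qquad\beta x_1=(u_1,v_1,\cdot)\in B_1\times I,\qquad u_0=u_1,\quad v_1=v_0,
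\]
and such that $\beta x_2$ is vertically below $\beta x_0$ in $A_1\times I$.

\emph{Deforming the equations.} Replace $x_0$ by $(\lambda u,v,t_0)$ and $x_m$ by $(u,\lambda v,t_m)$. Replace the displayed equations by $u_0=\lambda u_1$ and $v_1=\lambda v_0$. Let $\lambda$ go from $1$ to $0$.

Each of the three points is sent to a different box from its own, so the points and their images stay in the support of $\beta$. This keeps $|u|,|v|,|u_1|,|v_0|$, and hence $|u_0|,|v_1|$, away from $1$. We have $t_1\ne t_2$, since $\beta x_1$ and $\beta x_2$ lie in different boxes. We have $\beta x_2\ne\beta x_0$, since $x_2\ne x_0$. So the total zero set is compact.

\emph{Counting.} At $\lambda=0$ the system is triangular.
\begin{itemize}
\item[a)] $x_0\in C_2$ and $\beta_sx_0\in C_1$. The signed count of pairs $(s,x_0)$ is $\pm1$, by Lemma \ref{barbell}.
\item[b)] $x_2\in D_2$, and $\beta_sx_2$ lies on the vertical segment from $\beta_sx_0$ down to $\partial V$. The upper end of this segment is on the $N_2$ side of $\beta_s(D_2)$. The lower end is fixed by $\beta_s$, so it is on the $N_1$ side. Hence the count is $\pm1$.
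\item[c)] $x_1$ lies on the vertical segment from $\partial V$ up to $x_2$, and $\beta_sx_1\in D_1$. The image of this segment runs from $\partial D_2$ to $A_1\times I$, and $D_1$ separates these sets. Hence the count is $\pm1$.
\end{itemize}
The signs in b) and c) do not depend on the earlier unknowns, because $\beta_s$ preserves orientation and the sides involved are always the same. The total is $\pm1$.
\end{proof}

To raise $w$, we implant a given family along a moving circle. The circles form a Dax family (compare \cite{Ko}), in which one strand travels around another.

\begin{propo}\label{step}
Let $y:S^{d_w}\to G$ have $\deg W_\bb(y)=\pm1$. For large $m$ there is a family $h:S^{d_w}\times S^{n-3}\to G$ with $\deg W'_{(m,b_1,\dots,b_w)}(h)=\pm1$.
\end{propo}

\begin{proof}
We may assume that $y$ is supported in the interior of $\R\times D^{n-2}\times I$. Let $\Lambda$ bound the change of level under $y$, and take $m>2\Lambda+\max b_i+1$.

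By general position there is a $\tau$-equivariant immersed curve $\R\to\R^{n-1}$ whose only double points identify the parameters $m+j$ and $\frac12+j$, for $j\in\Z$. Thicken it to an equivariant, orientation preserving immersion $\phi$ of a thin tube. Write $z=(z_1,z'')\in\R\times\R^{n-3}$. We can arrange that, with the origin placed at the double point and for small $a$ and $z$,
\[
\phi(m+a,z)=(a,z_1,z''),\qquad\phi(\tfrac12+a,z)=(-z_1,a,z'').
\]
Let $\kappa:\R\to I$ be a $1$-periodic function equal to $0$ near $0$ and to $1$ near $\frac12$. Choose $0<\delta\ll\epsilon\ll1$. For $\sigma=(\sigma',\sigma'')\in S^{n-3}\subset\R^{n-3}\times\R$ define
\[
e_\sigma(a,z,t)=\Big(\phi\big(a,\ \delta z+\epsilon\kappa(a)(0,\sigma')\big),\ t-4\kappa(a)\sigma''\Big)
\]
on $\R\times D^{n-2}\times I$. Points $(m+a,z,\cdot)$ and $(\frac12+\tilde a,\tilde z,\cdot)$ are sent to the same vertical line exactly when
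\begin{equation}\label{cross}
a=-\delta\tilde z_1,\qquad\tilde a=\delta z_1,\qquad\epsilon\sigma'=\delta(z''-\tilde z'').
\end{equation}
In that case $|\sigma''|>1/2$, so their heights differ. Thus $e_\sigma$ is an equivariant embedding. Put $h_{s,\sigma}=e_\sigma y_se_\sigma^{-1}$, extended by the identity.

Give the piece $e_\sigma(\{(a,z)\}\times I)$ the index $a$. Every gap is within $1/4$ of $m-\frac12$ if $\sigma''>0$, and within $1/4$ of $\frac12-m$ if $\sigma''<0$.

Write a solution as $x_0,x_*,x_1,\dots,x_w$, where $x_*$ corresponds to $m$. By Lemma \ref{gaps} and the choice of $m$, we have $\mu_i=\nu_i=0$ for $1\le i\le w$. So $x_0,x_1,\dots,x_w$ lie in one piece, and hence so does $x_*$. Then $\mu_*=0$, which forces $\nu_*>0$ and $\sigma''>0$. In the coordinates of the tube, and after translating by a power of $\tau$, the conditions are therefore the following.
\begin{itemize}
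\item The points $x_0,x_1,\dots,x_w$ form a solution for $y_s$ and $\bb$.
\item The point $x_*$ lies between $x_0$ and $x_1$.
\item The points $y_sx_0=(a,z,\cdot)$ and $y_sx_*=(\frac12+\tilde a,\tilde z,\cdot)$ satisfy \eqref{cross}, and $\sigma''>0$.
\end{itemize}
This change of coordinates does not affect signs, since $e_\sigma$ preserves orientation.

Let $\delta$ tend to $0$ in \eqref{cross}. The total zero set is compact. Indeed, the solutions for $y$ form a compact set modulo $\tau$, and the levels of $y_sx_0$, $y_sx_*$, $y_sx_1$ stay near $0$, $\frac12$, $b_1$. We reach a triangular system.
\begin{itemize}
\item[a)] $\sigma'=0$ and $\sigma''>0$. The count is $\pm1$.
\item[b)] $(s,x_0,\dots,x_w)$ is a solution for $y$ with $\lev y_sx_0=0$. After a perturbation the solutions for $y$ form a closed $1$-manifold. On it, $\lev x_0$ and $\lev y_sx_0$ are homotopic maps to $\R/\Z$. So the count is $\deg W_\bb(y)=\pm1$.
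\item[c)] $\lev y_sx_*=\frac12$. The image under $y_s$ of the segment from $x_0$ to $x_1$ runs from level $0$ to level $b_1\ge1$. So the count is $1$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{diffeos}, 2)]
We first pass from products of spheres to spheres. Given $h:S^a\times S^b\to G$, and base points $s_0,t_0$, the family
\[
h(s,t)\,h(s_0,t)^{-1}\,h(s_0,t_0)\,h(s,t_0)^{-1}
\]
is the identity on $S^a\vee S^b$, so it factors through $S^{a+b}$. Suppose that $b\ge1$, and that either $a\ge1$ or $h(s_0,\cdot)$ is the identity. Then the last three factors have degree zero. By Lemma \ref{add}, the new family has the same $\deg W$ or $\deg W'$ as $h$, whichever is defined.

Now let $h:S^{d_w-1}\to G$ be based, with $\deg W'_\bb(h)=\pm1$. Conjugating $h$ by the translations by $\theta e_1$, for $\theta\in\R/\Z$, gives a family over $S^{d_w-1}\times S^1$. Its invariant $W_\bb$ is $\WW_\bb(h)$, which has degree $\pm1$. So we obtain a class in $\pi_{d_w}G$ with $W_\bb=\pm1$.

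Since $d_w+n-3=d_{w+1}-1$, Proposition \ref{step} then gives a class in $\pi_{d_{w+1}-1}G$ with $W'=\pm1$. Proposition \ref{two} starts the induction, because $d_2-1=n-4$.
\end{proof}

\section{Homotopy groups of the spaces of metrics}\label{final}

Let $\gamma\in\mathcal P$ and use the chart \eqref{chart}. A small compactly supported isotopy of $X/\langle\gamma\rangle$ moves the closed geodesic to a curve that embeds in $M$. Let $\psi$ be the lift to $X$ of its final map. For small $\epsilon$, the tube $\psi(\{|x'|\le\epsilon\})$ covers an embedded solid torus in $M$.

Let $h_s$ be a family in $G$. After a homotopy it is supported in $\{|x'|<\epsilon\}$, and $\psi h_s\psi^{-1}$ then defines a family $\varphi^\gamma_s$ of diffeomorphisms of $M$ with support in that solid torus. If $g\in\mathcal M$, the push-forward metrics $\varphi_s^\gamma g$ form a continuous family in $\mathcal M$.

\begin{proof}[Proof of Theorem \ref{main}]
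The theorem will follow from Theorem \ref{diffeos} and the next claim.

\begin{claim}
Let $g\in MET^{\le0}(M)$ and $\gamma,\delta\in\mathcal P$. Then $\WW^\delta(\varphi^\gamma_sg)-\WW^\delta(g)$ equals $\WW(h)$ if $\delta=\gamma$, and is zero otherwise.
\end{claim}

To prove the claim, work in the chart of $\delta$. Let $\mathcal T$ be the group of homeomorphisms of $\R\times D^{n-1}$ that commute with $\tau$. It acts on systems of tails on the open cylinder. By uniform continuity, a family in $\mathcal T$ takes a system to a family of systems.

Let $\tilde\varphi_s$ be the lift of $\varphi^\gamma_s$ that is the identity outside the $\Gamma$-translates of the tube. It commutes with $\Gamma$ and moves points a bounded distance. So it extends by the identity to $\partial X$ and gives a family in $\mathcal T$. It is an isometry from $g$ to $\varphi^\gamma_sg$, so
\[
c^{\varphi_s^\gamma g}=\tilde\varphi_s\cdot c^g.
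\]

The stabilizers of the translates of the tube are the conjugates of $\langle\gamma\rangle$. The stabilizer of an axis is infinite cyclic, and a primitive element with that axis generates it. By the choice of $\mathcal P$, the group $\langle\delta\rangle$ therefore permutes the translates freely, except for the original tube when $\delta=\gamma$.

Choose one tube in each free orbit. Its end compactification is an $n$-ball, on which $\tilde\varphi_s$ is a family of homeomorphisms fixing the boundary. Deform this family to the identity by the Alexander trick, and transport the deformation by the powers of $\delta$. The tubes are locally finite and lie within a fixed distance of geodesics, so their visual diameters tend to zero. Hence these deformations fit together continuously on $\overline X$ and give a homotopy in $\mathcal T$.

This homotopy ends at the identity if $\delta\ne\gamma$. If $\delta=\gamma$ it ends at $\psi h_s\psi^{-1}$, which is homotopic to $h_s$ in $\mathcal T$. The claim now follows from homotopy invariance and Lemma \ref{add}.

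\medskip
\emph{Item 1.} There is a diffeomorphism $h\in G$ with $\WW(h)\ne0$. For $n=4$ use Proposition \ref{two}. For $n\ge5$ use Theorem \ref{diffeos}, 1), with the Hopf map in $\pi_3(S^2)$. The functions $\WW^\delta$ are constant on path components. So by the claim the metrics $\varphi^\gamma g$, for $\gamma\in\mathcal P$, lie in distinct components.

\medskip
Now let $k\ge1$ and $g\in\mathcal K$. By naturality, the reduced parts of $W^\delta$ and $W'^\delta$ are homomorphisms from $\pi_k(\mathcal K,g)$ to stable stems. Suppose that $x\in\pi_kG$ has a nonzero invariant $\theta$, of either kind, and let $x^\gamma\in\pi_k(\mathcal K,g)$ be the class of $\varphi^\gamma_sg$. By the claim, the invariant of $x^\gamma$ along $\delta$ is $\theta$ for $\delta=\gamma$ and zero otherwise. Thus $\pi_k(\mathcal K)$ maps onto an abelian group containing $\langle\theta\rangle^\infty$, and so is infinitely generated.

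The classes $x^\gamma$ commute, since any finitely many of them come from $\pi_k$ of a group of diffeomorphisms. So if $x$ and $\theta$ have the same order, these classes generate a copy of $\langle\theta\rangle^\infty$.

\medskip
\emph{Item 2} now follows from Theorem \ref{diffeos}, 2).

\medskip
\emph{Item 3.} Apply Theorem \ref{diffeos}, 1). For $n\ge5$ use $\eta^2\in\pi_4(S^2)$, which has order $2$ and is stably nonzero. For $n\ge7$ use Toda's element $\alpha_l\in\pi_{2l(p-1)+2}(S^3)$, which has order $p$ and is stably nonzero (\cite[Chapter XIII]{To2}, \cite[Section 12]{Ad}).

\medskip
\emph{Item 4.} Let $m=d_w-1$ or $m=d_w$, with $w\ge2$, and suppose that $\pi_q^{st}\ne0$ and $q<m$. By Freudenthal's theorem there is a stably nonzero map $S^{m+q}\to S^m$. Compose it with the class in $\pi_mG$ given by Theorem \ref{diffeos}, 2). By naturality the composite has a nonzero invariant. So $\pi_{m+q}(\mathcal K)$ is infinitely generated.

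Suppose that $n\le7$. The stems $1\le q\le n-4$ are nonzero, and $d_w\ge n-3$. Together with item 2 this covers the degrees from $d_w-1$ to $d_w+n-4=d_{w+1}-2$, and hence all $k\ge\max(1,n-4)$. The remaining cases are $k=1$ for $n=6,7$ and $k=2$ for $n=7$. They follow from item 3.

For general $n$, choose a prime $p\equiv1\pmod{n-2}$. Toda \cite{To1} showed that the powers $\beta_1^a$, for $0\le a<p$, of his element $\beta_1\in\pi^{st}_{2p(p-1)-2}$ are nonzero. Their stems are congruent to $-2a$ modulo $n-2$. The available values of $m$ are all the large integers in two consecutive residue classes modulo $n-2$. Since $p>n-2$, every large $k$ is of the form $m+q$ with $q<m$ one of these stems.

\medskip
\emph{Item 5.} Take $x\in\pi_1G$ from Theorem \ref{diffeos}, using 2) if $n=4$, and 1) with $\eta^2$ if $n\ge5$. Its invariant generates $\pi_0^{st}=\Z$ or $\pi_2^{st}=\Z/2$. So there are classes $u^\delta\in H^1(\mathcal K;\Z/2)$ such that $u^\delta(x^\gamma)$ is $1$ for $\delta=\gamma$ and $0$ otherwise. For distinct $\gamma_1,\dots,\gamma_k\in\mathcal P$, consider the torus
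\[
(s_1,\dots,s_k)\mapsto\varphi^{\gamma_1}_{s_1}\cdots\varphi^{\gamma_k}_{s_k}g
\]
in $\mathcal K$. The product $u^{\delta_1}\cdots u^{\delta_k}$ is nonzero on it exactly when $\{\delta_1,\dots,\delta_k\}=\{\gamma_1,\dots,\gamma_k\}$. So the products indexed by the $k$-element subsets of $\mathcal P$ are linearly independent.
\end{proof}

We end with a consequence of the argument for item 1.

\begin{add}
Let $(M,g)$ be a complete hyperbolic manifold of finite volume and dimension at least $4$. Then $M$ carries infinitely many hyperbolic metrics, each isometric to $g$ and equal to $g$ outside a compact set, no two of which are joined by a path of complete nonpositively curved metrics.
\end{add}

\begin{proof}
Take the metrics $\varphi^\gamma g$, for $\gamma\in\mathcal P$, from the proof of item 1.
\end{proof}

{\footnotesize
\begin{thebibliography}{BGS}
\bibitem[Ad]{Ad} J. F. Adams, On the groups $J(X)$, IV, \emph{Topology} 5 (1966), 21--71.
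\bibitem[BGS]{BGS} W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.
\bibitem[BS]{BS} J. M. Boardman and B. Steer, On Hopf invariants, \emph{Comment. Math. Helv.} 42 (1967), 180--221.
\bibitem[BG]{BG} R. Budney and D. Gabai, On the automorphism groups of hyperbolic manifolds, \emph{Int. Math. Res. Not.} 2025, no. 7, rnaf083.
\bibitem[Bu]{Bu} M. Bustamante, On the topology of the space of pinched negatively curved metrics with finite volume and identical ends, arXiv:1508.03553.
\bibitem[DS]{DS} C. Dru\c{t}u and M. Sapir, Tree-graded spaces and asymptotic cones of groups, \emph{Topology} 44 (2005), 959--1058.
\bibitem[Eb]{Eb} P. Eberlein, Lattices in spaces of nonpositive curvature, \emph{Ann. of Math.} 111 (1980), 435--476.
\bibitem[FJ]{FJ} F. T. Farrell and L. E. Jones, Negatively curved manifolds with exotic smooth structures, \emph{J. Amer. Math. Soc.} 2 (1989), 899--908.
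\bibitem[FO1]{FO1} F. T. Farrell and P. Ontaneda, On the topology of the space of negatively curved metrics, \emph{J. Differential Geom.} 86 (2010), 273--301.
\bibitem[FO2]{FO2} F. T. Farrell and P. Ontaneda, The space of nonpositively curved metrics of a negatively curved manifold, \emph{J. Differential Geom.} 99 (2015), 285--311.
\bibitem[Ko]{Ko} D. Kosanovi\'c, On homotopy groups of spaces of embeddings of an arc or a circle: the Dax invariant, arXiv:2111.03041.
\bibitem[LM]{LM} J. Lobo Fernandes and S. Mu\~noz-Ech\'aniz, Diffeomorphism groups of solid tori and the rational pseudoisotopy stable range, arXiv:2602.08140.
\bibitem[Ni]{Ni} W. Niu, Mapping class groups of negatively curved four-manifolds, arXiv:2609.24562.
\bibitem[To1]{To1} H. Toda, $p$-primary components of homotopy groups, IV, \emph{Mem. Coll. Sci. Univ. Kyoto Ser. A} 32 (1959), 297--332.
\bibitem[To2]{To2} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Studies 49, Princeton, 1962.
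\bibitem[Wa]{Wa} T. Watanabe, Theta-graph and diffeomorphisms of some 4-manifolds, arXiv:2005.09545.
\end{thebibliography}}
\end{document}
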